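\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{hales}{Theorem (Hales \cite{Hales})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\vol}{vol}

\title{The crystalline structure of congruent sphere packings with the most touching pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A packing of $n$ congruent balls is extremal if no packing of $n$ congruent balls has more touching pairs. In the plane, every extremal packing lies on a triangular lattice. We prove an approximate form of this crystallization theorem in $\R^3$, with no assumption on the positions of the balls. We first show that all but $o(n)$ of the centers of any extremal packing lie on $n^{o(1)}$ face-centered cubic lattices, so that a single lattice contains $n^{1-o(1)}$ of them. Next, we show that all but $\varepsilon n$ of the touching pairs are parallel to one of $O(\varepsilon^{-3})$ directions. Both results extend to all packings with at least $6n-\Delta$ touching pairs. The dependence on $\Delta$ is optimal, up to a subpolynomial factor in the first result. We also prove a stability version of Hales's theorem on twelve-neighbor packings which tolerates $o(r^2)$ defects in a cube of side $r$.
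\end{abstract}

\section{Introduction}

All balls in this paper have unit diameter. We identify a packing with its set of centers $X\subseteq\R^3$, so distinct points of $X$ are at distance at least $1$, and two balls touch when their centers are at distance exactly $1$. The \emph{contact number} of a finite packing is its number of touching pairs. We write $c(n)$ for the largest contact number of a packing of $n$ balls, and call a packing that attains it \emph{extremal}. The study of $c(n)$ goes back to Erd\H{o}s \cite{Erdos46,Erdos75}. In physics, extremal packings are the ground states of sticky hard spheres. We refer to \cite{BezKhan} for a survey.

The planar problem is well understood. Harborth \cite{Harborth} found that the maximum is $\lfloor 3n-\sqrt{12n-3}\rfloor$, and Heitmann and Radin \cite{HR} proved that every packing attaining it lies on a triangular lattice. Thus maximizing the number of contacts forces disks to form a crystal. Whether it forces balls to do the same is the three-dimensional crystallization problem for this model.

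In space, no ball touches more than twelve others \cite{SvdW}, and Bezdek and Reid \cite{BezReid} proved that $c(n)<6n-0.926n^{2/3}$. Good constructions come from the face-centered cubic lattice
\[
A_3=\tfrac{1}{\sqrt2}\{z\in\Z^3: z_1+z_2+z_3\text{ is even}\}.
\]
By an \emph{FCC lattice} we mean any isometric image of $A_3$, not necessarily containing the origin. Using a theorem of Barber and Erde \cite{BarErd}, Strachan \cite{Strachan} showed that the largest contact number $c_A(n)$ of an $n$-point subset of $A_3$ is $6n-(1+o(1))6\sqrt[3]{2}\,n^{2/3}$. See also Cicalese, Kreutz and Leonardi \cite{CKL}, who treat both $A_3$ and the hexagonal close packing. In particular,
\begin{equation}\label{eq:lower}
c(n)\geq 6n-8n^{2/3}\qquad\text{for all large }n.
\end{equation}
Strachan conjectured that $c(n)=c_A(n)$ for large $n$, that is, that some extremal packing lies on one FCC lattice.

The known results on the structure of large extremal packings are local. Every ball touches at least three others \cite{Strachan}, and by \eqref{eq:lower} most balls touch twelve. A \emph{close packing} is an infinite stack of triangular layers, each resting in the hollows of the one below. The following theorem settled a conjecture of L.~Fejes T\'oth.

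\begin{hales}
A non-empty packing in $\R^3$ in which every ball touches twelve others is a close packing.
\end{hales}

An extremal packing may have on the order of $n^{2/3}$ balls with fewer than twelve neighbors. So this theorem and the pigeonhole principle only provide a crystalline region with on the order of $n^{1/3}$ balls.

The obstacle to going further is \emph{twinning}. An FCC lattice can be replaced by its mirror image across a triangular layer without losing any contact, and repeating this in different directions produces infinitely many orientations. Friedrich, Kreutz and Schmidt \cite{FKS} showed that disk packings with nearly the most contacts are polycrystals, and Kreutz and Ziereis \cite{KZ} proved such a result for a class of energies in every dimension. Both use the fact that the lattice cannot change without a loss of energy, which is false for sticky spheres. The three-dimensional crystallization theorem of Flatley and Theil \cite{FT} concerns a different energy, with a three-body term.

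Our first result is an approximate form of the Heitmann--Radin theorem in space. It holds for every extremal packing. Here and below, $C$ denotes a positive absolute constant that may change from one occurrence to the next.

\begin{theorem}\label{thm:lattices}
For large $n$, all but $n\exp(-\tfrac12\sqrt{\log n})$ of the centers of any extremal packing of $n$ balls lie on at most $\exp(C\sqrt{\log n})$ FCC lattices. In particular, one FCC lattice contains $n^{1-o(1)}$ of the centers.
\end{theorem}

The second result concerns directions rather than positions, and has no loss depending on $n$. It says that extremal packings have long-range orientational order.

\begin{theorem}\label{thm:directions}
Let $0<\varepsilon<1$. In any extremal packing of $n$ balls, all but $\varepsilon n$ of the touching pairs are parallel to one of at most $C\varepsilon^{-3}$ directions.
\end{theorem}

These are special cases of the third result, which applies to any packing with average degree close to twelve.

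\begin{theorem}\label{thm:general}
Let $X$ be a packing of $n$ balls with contact number at least $6n-\Delta$, where $0<\Delta\leq n/2$, and put $\lambda=\sqrt{\log(n/\Delta)}$.
\begin{enumerate}
\item[(i)] All but $e^{-\lambda}n$ of the centers lie on at most $e^{C\lambda}\Delta^3/n^2$ FCC lattices.
\item[(ii)] For $0<\varepsilon<1$, all but $\varepsilon n$ of the touching pairs are parallel to one of at most $C\varepsilon^{-3}\Delta^3/n^2$ directions.
\end{enumerate}
\end{theorem}

Theorems \ref{thm:lattices} and \ref{thm:directions} follow by taking $\Delta=8n^{2/3}$, as \eqref{eq:lower} allows. For bounded $n$, Theorem \ref{thm:directions} is trivial.

The quantity $\Delta^3/n^2$ cannot be improved. To see this, take $q$ well separated copies of an extremal packing of $m$ balls, with $m$ large. Then $n=qm$, and we may take $\Delta=8qm^{2/3}$, so that $q=\Delta^3/(512n^2)$. Move the copies so that no two share a contact direction and no squared distance between centers of different copies is an integer. Each direction then accounts for at most $m$ touching pairs. Each FCC lattice contains at most $m$ centers, since its squared distances are integers. So at least $q/2$ directions, or lattices, are needed to cover half of the pairs, or centers.

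The fourth result is a local one. The contacts of a close packing are parallel to the edges of two FCC lattices that are mirror images in a triangular layer. We show that this survives the presence of defects, provided they are too few to form a wall.

\begin{theorem}\label{thm:local}
Let $X$ be a finite packing and $Q$ a cube of side $r\geq C$. Suppose that at most $\delta r^2$ centers in the concentric cube of side $20r$ touch fewer than twelve others. Then there are FCC lattices $L$ and $L'$ through the origin, mirror images in a triangular layer, such that $y-x\in L\cup L'$ for all but $C\sqrt{\delta}\,r^3$ of the touching pairs $x,y\in Q$.
\end{theorem}

The scale $r^2$ is the right one, since two unrelated crystals can meet along a plane at the cost of $O(r^2)$ defects.

The proofs rest on the fact that the orientations reachable by twinning form a tree. This is essentially \'Swierczkowski's theorem \cite{Swier} on chains of tetrahedra, and it is familiar in crystallography \cite{RMRK}. We observe that a segment parallel to a twin plane cannot cross the corresponding edge of the tree. Averaging over paths made of two such segments, as in the usual proof of the Poincar\'e inequality, shows that two branches of the tree cannot both occupy much volume unless there is a wall of defects. Applying this on about $\sqrt{\log n}$ scales bounds the denominators of the coordinates of the centers.

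We do not determine the coefficient of $n^{2/3}$ in $c(n)$, or even show that it exists. We also do not know whether the subpolynomial loss in Theorem \ref{thm:lattices} is needed, and we expect that it is not.

\begin{conjecture}
There is a constant $a>0$ such that every extremal packing of $n$ balls has at least $an$ centers on one FCC lattice.
\end{conjecture}

\section{The local structure of a packing}

In this section we assign an orientation to the points of a finite packing $X$ that are away from its defects, and describe how this orientation can change.

\subsection{Cells and defects}

We use the following standard facts about a close packing. Its Delaunay cells are regular tetrahedra and octahedra with unit edges, and they tile space face to face. Their edges are exactly the touching pairs, and all other distances between centers are at least $\sqrt2$. Each cell has diameter at most $\sqrt2$, circumradius at most $1/\sqrt2$ and volume at least $\sqrt2/12$. Every point of space is within $1/\sqrt2$ of a center.

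Call a center \emph{deficient} if it touches fewer than twelve others. Call a center $x$ \emph{regular} if $X$ agrees with some close packing in the closed ball $B(x,10)$, and \emph{irregular} otherwise.

\begin{lemma}\label{lem:regular}
There is an absolute constant $R$ such that every irregular center is within distance $R$ of a deficient center.
\end{lemma}

\begin{proof}
Suppose not. Then for each $k$ there is a packing $X_k$ in which the origin is an irregular center and no center in $B(0,k)$ is deficient. Passing to a subsequence, $X_k$ converges on bounded sets to a packing $Y$ containing the origin, in which every ball touches twelve others. By Hales's theorem, $Y$ is a close packing.

For $y\in Y\cap B(0,20)$, let $y^k$ be the point of $X_k$ converging to $y$. For large $k$, these include all points of $X_k\cap B(0,19)$. Let $y\in Y\cap B(0,17)$. Each of the twelve neighbors of $y^k$ has the form $z^k$ with $z$ touching $y$, because the other distances in $Y$ are at least $\sqrt2$. There are only twelve such $z$, so $y^k$ touches all the corresponding $z^k$.

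It follows that each cell $P$ of $Y$ inside $B(0,17)$ corresponds to a copy of its edge graph in $X_k$, with unit edges and distinct vertices. This copy is congruent to $P$. For a tetrahedron this is clear. For an octahedron, the four common neighbors of two opposite vertices lie on a circle and form a $4$-cycle with equal sides, so they form a unit square.

Hence there is an isometry $g_P$ with $g_P(y)=y^k$ for all vertices $y$ of $P$, and $g_P$ tends to the identity as $k\to\infty$. If two cells share a face, their isometries agree on a triangle and both preserve orientation, so they are equal. The cells meeting the interior of $B(0,15)$ are connected through faces, so they all have the same isometry $g$, and $g(0)=0$. Thus $X_k$ agrees with the close packing $g(Y)$ in $B(0,10)$, a contradiction.
\end{proof}

A packing with contact number at least $6n-\Delta$ has at most $2\Delta$ deficient centers. A ball of radius $R$ contains boundedly many centers, so
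\begin{equation}\label{eq:irregular}
\text{such a packing has at most $C\Delta$ irregular centers.}
\end{equation}

We split space into three parts. Let $Z$ be the union of the closed balls of radius $3$ around the irregular centers. Let $\Omega$ be the set of points outside $Z$ that are within distance $1$ of $X$, and let $V$ be the set of all remaining points. If $X$ has $n$ centers then
\begin{equation}\label{eq:volume}
\vol(\Omega)\leq \tfrac{4\pi}{3}n<5n.
\end{equation}

Let $p\in\Omega$. Any center $x$ within distance $1$ of $p$ is regular, so $X$ agrees with a close packing in $B(x,10)$. The cells of this close packing near $p$ have their circumscribed balls inside $B(x,10)$. They are therefore Delaunay cells of $X$, and do not depend on the choices made. From now on, a \emph{cell} is a Delaunay cell of $X$ that meets $\Omega$. There are finitely many cells, and they tile $\Omega$ face to face.

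Every point near $p$ is within $1/\sqrt2$ of $X$, so $\Omega$ is open. The set $V$ is also open. Hence a path that avoids $Z$ lies entirely in $\Omega$ or entirely in $V$.

The next lemma converts statements about volume into statements about balls.

\begin{lemma}\label{lem:count}
Suppose $X$ has contact number at least $6n-\Delta$. Let $\mathcal F$ be a family of cells that covers all of $\Omega$ except for a set of volume $W$. Then all but $C(\Delta+W)$ of the centers are vertices of cells in $\mathcal F$, and all but $C(\Delta+W)$ of the touching pairs are edges of cells in $\mathcal F$.
\end{lemma}

\begin{proof}
By \eqref{eq:irregular}, at most $C\Delta$ centers are within distance $5$ of an irregular center. Any other center $x$ is surrounded by cells contained in $\Omega$, and each touching pair containing $x$ is an edge of one of them. At most $12W/\sqrt2$ cells contained in $\Omega$ are missing from $\mathcal F$, and each has at most $6$ vertices and $12$ edges.
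\end{proof}

\subsection{The twinning tree}

An \emph{orientation} is an FCC lattice containing the origin. The edge vectors of a cell $P$ generate an orientation, which we denote by $L(P)$.

A \emph{layer plane} of an orientation is a plane through the origin spanned by two of its unit vectors at an angle of $60^\circ$. The lattice $A_3$ has four layer planes, with normals
\[
u_1=(1,1,1),\quad u_2=(1,-1,-1),\quad u_3=(-1,1,-1),\quad u_4=(-1,-1,1).
\]
Any two of them meet at the angle $\arccos(1/3)$.

Let $\T$ be the graph whose vertices are all the orientations, in which each orientation is joined to its mirror images in its four layer planes. For an edge $e$ we write $H_e$ for the mirror plane, which is a layer plane of both ends of $e$. The first part of the next lemma is a form of the theorem in \cite{Swier}, and we include its short proof.

\begin{lemma}\label{lem:tree}
The graph $\T$ is a $4$-regular forest. If $L$ and $L'$ are at distance at most $k$ in $\T$, then $L'\subseteq 3^{-k}L$.
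\end{lemma}

\begin{proof}
We may start from $L=A_3$. The reflections in its layer planes are $R_i=I-\frac23u_iu_i^{\mathsf T}$. A walk of length $k\geq1$ from $A_3$ that never uses the same mirror plane twice in a row ends at $MA_3$, where $M=R_{i_1}\cdots R_{i_k}$ and consecutive indices are distinct.

The matrix $3R_i$ has integer entries and is congruent to $u_iu_i^{\mathsf T}$ modulo $3$. Since $u_i^{\mathsf T}u_j=-1$ for $i\neq j$, we get
\[
3^kM\equiv(-1)^{k-1}u_{i_1}u_{i_k}^{\mathsf T}\pmod 3.
\]
The right side is non-zero modulo $3$, so $M$ is not an integer matrix. On the other hand, an orthogonal map preserving $A_3$ permutes its six vectors of length $\sqrt2$, and so is a signed permutation matrix. Hence $MA_3\neq A_3$, and no such walk is closed. This proves the first claim.

For the second claim, the formula $3R_iz=3z-2(u_i^{\mathsf T}z)u_i$ shows that $3R_iA_3\subseteq A_3$. Therefore $3^kMA_3\subseteq A_3$.
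\end{proof}

It is convenient to add to $\T$ an isolated vertex $\varnothing$, which stands for empty space. We define
\[
\sigma(p)=\begin{cases}L(P)&\text{if $p\in\Omega$ lies in the interior of the cell $P$,}\\ \varnothing&\text{if $p\in V$.}\end{cases}
\]
Thus $\sigma$ is defined almost everywhere outside $Z$, and it takes finitely many values in $\T$.

Call a polygonal path \emph{generic} if it meets no edge of a cell and none of its vertices lies in the plane of a face of a cell. Almost every translate of a given polygonal path is generic.

\begin{lemma}\label{lem:walk}
Along a generic path that avoids $Z$, the successive values of $\sigma$ form a walk in $\T$. This walk does not traverse an edge $e$ while the path moves parallel to $H_e$.
\end{lemma}

\begin{proof}
If the path lies in $V$, then $\sigma$ is constant along it. Otherwise it lies in $\Omega$, and it passes from a cell $P$ to the next cell $P'$ by crossing a common triangular face transversally. The edge vectors of this face generate a triangular layer of both $L(P)$ and $L(P')$. Exactly two orientations contain a given triangular layer, and they are mirror images in its plane. So either $L(P)=L(P')$, or the two are joined by an edge $e$ and the face is parallel to $H_e$. In the second case the path is not moving parallel to $H_e$, since the crossing is transversal.
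\end{proof}

\section{The orientation of a packing inside a cube}

In this section we show that $\sigma$ is concentrated near one vertex of $\T$ in any cube with few defects, and we prove Theorem \ref{thm:local}.

Let $Q$ be a closed cube of side $r\geq1$. We write $m(Q)$ for the number of irregular centers in the concentric cube of side $15r$. For a set $S$ of vertices of $\T$, put
\[
w(S)=\vol\{p\in Q:\sigma(p)\in S\}.
\]

We will connect pairs of points of $Q$ by paths chosen in a translation-invariant way. Suppose that to each $t\in Q-Q$ we measurably assign a path $\Gamma_t$ from $0$ to $t$, made of at most two segments and of length at most $6r$. We connect $x,y\in Q$ by the path $x+\Gamma_{y-x}$. By Fubini's theorem, this path is generic for almost all pairs $(x,y)$.

\begin{lemma}\label{lem:paths}
If $K$ is a ball or cube of diameter $s\leq 6r$, then the pairs $(x,y)\in Q\times Q$ whose path meets $K$ form a set of measure at most $Cs^2r^4$. The pairs whose path meets $Z$ form a set of measure at most $Cm(Q)r^4$.
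\end{lemma}

\begin{proof}
Fix $t=y-x$. If the path meets $K$, then $x\in K-\Gamma_t$, and this set has volume at most $Cs^2r$. Integrating over $t\in Q-Q$, which has volume $8r^3$, gives the first claim.

Every point of a path is within $3r$ of one of its ends. So at most $m(Q)$ of the balls that make up $Z$ can meet any of the paths. Each of these balls has diameter $6\leq 6r$, and the second claim follows from the first.
\end{proof}

A \emph{branch} at an orientation $L$ is one of the four trees obtained by deleting $L$ from its component of $\T$. The following estimate is the key step.

\begin{lemma}\label{lem:branches}
If $B$ and $B'$ are distinct branches at the same orientation, then
\[
w(B)\,w(B')\leq Cm(Q)r^4.
\]
\end{lemma}

\begin{proof}
Let $e$ and $e'$ be the edges joining that orientation to $B$ and $B'$. The planes $H_e$ and $H_{e'}$ meet at the angle $\arccos(1/3)$. Let $b$ be a unit vector in $H_{e'}$ perpendicular to $H_e\cap H_{e'}$. Its component normal to $H_e$ has length $\sqrt8/3$. So each vector $t$ can be written uniquely as
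\[
t=t_1+t_2,\qquad t_1\in H_e,\quad t_2\in\R b,
\]
and then $|t_2|\leq1.1|t|$ and $|t_1|\leq2.1|t|$. Let $\Gamma_t$ run from $0$ to $t_1$ and then to $t$. For $t\in Q-Q$, its length is at most $3.2\sqrt3\,r<6r$.

Take $x,y\in Q$ with $\sigma(x)\in B$ and $\sigma(y)\in B'$. Suppose that their path is generic and avoids $Z$, and let $z$ be its corner. A walk can leave $B$ only through $e$, and the segment from $x$ to $z$ is parallel to $H_e$. So $\sigma(z)\in B$ by Lemma \ref{lem:walk}. The segment from $y$ to $z$ is parallel to $H_{e'}$, so in the same way $\sigma(z)\in B'$. This is impossible.

Hence the path meets $Z$ for almost every such pair $(x,y)$, and Lemma \ref{lem:paths} gives the result.
\end{proof}

\begin{lemma}\label{lem:cube}
There is an absolute constant $C_0\geq1$ with the following property. For every cube $Q$ of side $r\geq1$ there is a vertex $v(Q)$ of $\T$ such that, outside a subset of $Q$ of volume at most $C_0m(Q)r$, the value of $\sigma$ is defined and is at distance at most $1$ from $v(Q)$.

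Moreover, if $v(Q)\neq\varnothing$, then it has a neighbor $v'$ such that $\sigma\in\{v(Q),v'\}$ outside a subset of $Q$ of volume at most $C\big(m(Q)r+\sqrt{m(Q)}\,r^2\big)$.
\end{lemma}

\begin{proof}
Write $m=m(Q)$, and let $c>0$ be a sufficiently small absolute constant. If $m\geq cr^2$, then the claim holds with $v(Q)=\varnothing$, as long as $C_0\geq1/c$. So assume that $m<cr^2$. Then $\vol(Q\cap Z)\leq Cm$, and $U=\vol(Q\setminus Z)$ is at least $3r^3/4$.

Let $w_1\geq w_2\geq\cdots$ be the weights of the components of $\T$, so that $\sum_i w_i=U$. By Lemma \ref{lem:walk}, a generic segment must meet $Z$ if the values of $\sigma$ at its ends lie in different components. Applying Lemma \ref{lem:paths} to straight segments gives
\[
U(U-w_1)\leq\sum_i w_i(U-w_i)\leq Cmr^4.
\]
So the heaviest component accounts for all of $Q$ except for a set of volume $Cmr$. In particular $w_1\geq r^3/2$. If this component is $\{\varnothing\}$, we take $v(Q)=\varnothing$ and are done.

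Otherwise, let $v=v(Q)$ be a centroid of this weighted tree, that is, a vertex at which every branch has weight at most $w_1/2$. Let $v_1$ be a neighbor of $v$. The branch at $v_1$ that contains $v$ is the complement, in the component, of the branch at $v$ that contains $v_1$. It therefore has weight at least $w_1/2\geq r^3/4$. By Lemma \ref{lem:branches}, each of the other three branches at $v_1$ has weight at most $Cmr$. As $v_1$ varies, these twelve branches contain every vertex of the component at distance at least $2$ from $v$. This proves the first claim.

For the second claim, let $v'$ be the neighbor of $v$ in the heaviest branch at $v$. By Lemma \ref{lem:branches}, each of the other three branches at $v$ has weight at most $C\sqrt m\,r^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The cube $Q$ contains at most $Cr^3$ touching pairs, so we may assume that $\delta\leq1$. We may also assume that $r\geq\max\{20,R\}$. Let $Q^+$ be the concentric cube of side $r+4$. Since $15(r+4)+2R\leq20r$, Lemma \ref{lem:regular} gives $m(Q^+)\leq C\delta r^2$.

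Apply Lemma \ref{lem:cube} to $Q^+$. If $v(Q^+)\neq\varnothing$, take $L=v(Q^+)$ and $L'=v'$. Otherwise take any two adjacent orientations. In both cases, $\sigma\in\{L,L'\}$ on all of $\Omega\cap Q^+$ except for a set of volume $C\sqrt\delta\,r^3$. So at most $C\sqrt\delta\,r^3$ cells contained in $\Omega\cap Q^+$ have some other orientation.

At most $Cm(Q^+)$ touching pairs in $Q$ have a center within distance $5$ of an irregular center. As in Lemma \ref{lem:count}, every other touching pair in $Q$ is an edge of a cell contained in $\Omega\cap Q^+$. The theorem follows.
\end{proof}

\section{The contact directions of a packing}

In this section we prove part (ii) of Theorem \ref{thm:general}, and hence Theorem \ref{thm:directions}.

Tile space by a grid of cubes of side $r\geq1$. Each irregular center is counted by $m(Q)$ for at most $16^3$ cubes of the grid. So \eqref{eq:irregular} gives
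\begin{equation}\label{eq:sum}
\sum_Q m(Q)\leq C\Delta.
\end{equation}

Keep those cubes $Q$ for which $v(Q)\neq\varnothing$ and $C_0m(Q)r\leq r^3/2$, and discard the rest. At least half the volume of each kept cube lies in $\Omega$. By \eqref{eq:volume}, we keep at most $10n/r^3$ cubes. For a discarded cube we have $\vol(Q\cap\Omega)\leq2C_0m(Q)r$. Indeed, this follows from Lemma \ref{lem:cube} if $v(Q)=\varnothing$, and otherwise $r^3<2C_0m(Q)r$.

Let $\mathcal L$ consist of the orientations $v(Q)$ of the kept cubes, together with their neighbors in $\T$. Then $|\mathcal L|\leq50n/r^3$. By Lemma \ref{lem:cube} and \eqref{eq:sum}, the cells $P$ with $L(P)\in\mathcal L$ cover all of $\Omega$ except for a set of volume $C\Delta r$. The unit vectors of an orientation determine six directions. So by Lemma \ref{lem:count} there is an absolute constant $C_1$ such that all but $C_1\Delta r$ of the touching pairs are parallel to one of $300n/r^3$ directions.

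Now put $r=\varepsilon n/(C_1\Delta)$. If $r\geq1$, we obtain at most $300C_1^3\varepsilon^{-3}\Delta^3/n^2$ directions, as required. If $r<1$, then this number exceeds $6n$, and we can use the directions of all the touching pairs. This completes the proof of part (ii).

\section{Covering a packing by FCC lattices}

In this section we prove part (i) of Theorem \ref{thm:general}, and hence Theorem \ref{thm:lattices}.

Two cells with the same orientation need not lie on the same lattice, because the thin twinned layers between them can shift one relative to the other. To control this shift, we bound how far $\sigma$ moves in $\T$ at \emph{every} point of a typical segment. Lemma \ref{lem:tree} then bounds the denominators of the shift.

Fix integers $k\geq2$ and $J\geq0$, and let $Q$ be a cube of side $r=k^J$. Divide $Q$ into $k^3$ equal cubes, and repeat this until the cubes have side $1$. We call all the closed cubes obtained in this way, including $Q$ itself, the \emph{subcubes} of $Q$. A subcube $K$ of side $s$ is \emph{sparse} if
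\[
2C_0k^3\,m(K)<s^2.
\]
A segment in $Q$ is \emph{clear} if every subcube that it meets is sparse.

\begin{lemma}\label{lem:depth}
A clear segment avoids $Z$. If a generic clear segment lies in $\Omega$, then $v(Q)\neq\varnothing$, and the vertices of all the cells that it passes through lie in a single translate of $3^{-(2J+1)}v(Q)$.
\end{lemma}

\begin{proof}
A sparse subcube $K$ of side $1$ has $m(K)=0$. So it is disjoint from $Z$, which proves the first claim. Also, by Lemma \ref{lem:cube}, $\sigma$ is within distance $1$ of $v(K)$ almost everywhere on such a subcube.

Next let $K'\subseteq K$ be sparse subcubes of sides $s/k$ and $s$. The exceptional set of $K$ in Lemma \ref{lem:cube} has volume at most
\[
C_0m(K)s<\tfrac12(s/k)^3=\tfrac12\vol(K').
\]
The exceptional set of $K'$ also has volume less than $\frac12\vol(K')$. So at some point of $K'$ the value of $\sigma$ is within distance $1$ of both $v(K)$ and $v(K')$. Hence these two vertices are at distance at most $2$.

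Now let a generic clear segment in $\Omega$ pass through a cell $P$, and choose a point $p$ of the segment in the interior of $P$. Take subcubes
\[
p\in K_0\subseteq K_1\subseteq\dots\subseteq K_J=Q,
\]
where $K_j$ has side $k^j$. All of them are sparse. We have $\sigma=L(P)$ on a subset of $K_0$ of positive volume, so $L(P)$ is within distance $1$ of $v(K_0)$. It is therefore within distance $2J+1$ of $v(Q)$. In particular $v(Q)\neq\varnothing$.

By Lemma \ref{lem:tree}, the difference of any two vertices of $P$ lies in $3^{-(2J+1)}v(Q)$. Consecutive cells along the segment have a vertex in common, and the second claim follows.
\end{proof}

\begin{lemma}\label{lem:clear}
There is a point $x_Q\in Q$ such that the segment from $x_Q$ to $y$ is generic and clear for all $y\in Q$ outside a set of volume
\[
W(Q)=C(J+1)k^3m(Q)r.
\]
\end{lemma}

\begin{proof}
Fix one of the $J+1$ side lengths $s$. The sum of $m(K)$ over the subcubes $K$ of side $s$ is at most $16^3m(Q)$. So at most $Ck^3m(Q)/s^2$ of these subcubes are not sparse. By Lemma \ref{lem:paths}, each of them meets the segment from $x$ to $y$ for a set of pairs $(x,y)$ of measure at most $Cs^2r^4$.

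Summing over $s$, the pairs whose segment is not clear have measure at most $C(J+1)k^3m(Q)r^4$. The pairs whose segment is not generic have measure zero. Averaging over $x\in Q$ gives the required point.
\end{proof}

We can now prove part (i). Tile space by a grid of cubes of side $r=k^J$. This time, keep those cubes $Q$ for which $x_Q\in\Omega$ and $W(Q)\leq r^3/2$.

Consider a kept cube $Q$. Every clear segment from $x_Q$ avoids $Z$ and so lies in $\Omega$. Thus at least half the volume of $Q$ lies in $\Omega$, and by \eqref{eq:volume} we keep at most $10n/r^3$ cubes. By Lemmas \ref{lem:depth} and \ref{lem:clear}, all of $Q$ except for a set of volume $W(Q)$ is covered by cells whose vertices lie in one translate of $3^{-(2J+1)}v(Q)$. This is the translate containing the vertices of the cell around $x_Q$. It is a union of $27^{2J+1}$ translates of $v(Q)$, each of which is an FCC lattice.

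For a discarded cube we have $\vol(Q\cap\Omega)\leq2W(Q)$. Indeed, if $x_Q\notin\Omega$, then no clear segment from $x_Q$ ends in $\Omega$, and otherwise $r^3<2W(Q)$.

By \eqref{eq:sum} we have $\sum_QW(Q)\leq C(J+1)k^3\Delta r$. Lemma \ref{lem:count} now shows that
\begin{equation}\label{eq:cover}
\text{all but }\;C(J+1)k^3\Delta r\;\text{ centers lie on at most }\;\frac{10\cdot27^{2J+1}\,n}{r^3}\;\text{ FCC lattices.}
\end{equation}

It remains to choose $k$ and $J$. Recall that $n/\Delta=e^{\lambda^2}$. Suppose first that $\lambda$ exceeds a sufficiently large absolute constant. Let $k=\lceil e^\lambda\rceil$, and let $J$ be the largest integer with $k^{J+5}\leq n/\Delta$. Then $0\leq J\leq\lambda-5$ and
\[
\frac{n}{k^6\Delta}<r\leq\frac{n}{k^5\Delta}.
\]
The number of exceptional centers in \eqref{eq:cover} is at most $C\lambda n/k^2\leq e^{-\lambda}n$. The number of lattices is at most
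\[
10\cdot27^{2\lambda}k^{18}\,\frac{\Delta^3}{n^2}\leq e^{C\lambda}\,\frac{\Delta^3}{n^2}.
\]

If instead $\lambda$ is bounded, we use one lattice for each center. Since $\lambda\geq\sqrt{\log2}$, we have $n=e^{3\lambda^2}\Delta^3/n^2\leq e^{C\lambda}\Delta^3/n^2$. This completes the proof of Theorem \ref{thm:general}.

\end{document}
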